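# $K_1$ and zero-cycles of K3 surfaces over $p$-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every K3 or abelian surface over a $p$-adic field has only finitely many torsion zero-cycle classes. Equivalently, its étale regulator on $K_1$ has finite cokernel in its natural target. There is no hypothesis on $p$, the reduction or the Picard number. We also prove Colliot-Thélène's conjecture on the Albanese kernel for all surfaces over $p$-adic fields, and up to finite exponent in all dimensions. Finally, we prove the Hodge-$\mathcal D$-conjecture for every K3 and abelian surface, over $\mathbb C$ and at places of good reduction.

## 1. Introduction

Throughout, $K$ is a finite extension of $\mathbb Q_p$. A *variety* or *surface* is smooth, projective and geometrically connected. We write $A_0(X)\subset CH_0(X)$ for the classes of degree zero, and $T(X)\subset A_0(X)$ for the kernel of the Albanese map.

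Del Angel and Müller-Stach [dAMS] used an inhomogeneous Picard–Fuchs equation to detect an indecomposable class in $CH^2(X,1)$ on the very general member of a pencil of K3 surfaces. The question behind such constructions is whether $CH^2(X,1)$ is as large as cohomology allows.

Over $\mathbb C$ this is Beilinson's Hodge-$\mathcal D$-conjecture. Over $K$ the question is expressed by the exact sequence of Bloch and Merkurjev–Suslin for a surface $X$:
$$0\to CH^2(X,1)\otimes\mathbb Q/\mathbb Z\xrightarrow{\ \rm reg\ }N^1H^3_{\text{ét}}(X,\mathbb Q/\mathbb Z(2))\to CH_0(X)_{\rm tors}\to0. \tag{1}$$
Here $N^1$ denotes the classes that vanish at the generic point.

### Previous results

*Torsion.* The group $CH_0(X)_{\rm tors}$ is finite if $p_g=0$ (Colliot-Thélène–Raskind, Salberger; see [CT]). It can be infinite for surfaces of degree at least 5 in $\mathbb P^3$ (Asakura–Saito [AS], Asakura [As]).

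For $p_g>0$, finiteness of the prime-to-$p$ part was known in special cases of good reduction. These include products of elliptic curves (Spiess [Sp]) and certain ordinary abelian surfaces (Sreekantan [Sr]). Finiteness including the $p$-part was known only in examples, the first being an elliptic K3 surface over $\mathbb Q_p$ (Asakura–Sato [ASa]).

*The Albanese kernel.* Colliot-Thélène conjectured that $T(X)$ is the direct sum of a finite group and a divisible group ([CT, 1.4], [RS, 3.5.4]). Saito and Sato [SS] proved the prime-to-$p$ part. The full statement was known for products of curves with restricted reduction (Raskind–Spiess, Gazaki–Leal), and for surfaces dominated by such products (Gazaki–Love, Gazaki–Rathore). See [GR].

*The real regulator.* Chen and Lewis [CL] proved the Hodge-$\mathcal D$-conjecture for *general* complex K3 and abelian surfaces.

### New results

**Theorem A.** *Let $X$ be a K3 surface or an abelian surface over $K$, or more generally a surface of Kodaira dimension $\le0$. Then $T(X)$ is the direct sum of a finite group and a $\mathbb Q$-vector space. In particular $CH_0(X)_{\rm tors}$ is finite, and the regulator in (1) has finite cokernel.*

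**Theorem B.** *For every variety $X$ over $K$, the group $T(X)$ is the direct sum of a divisible group and a group of finite exponent. If $X$ is a surface, the latter group is finite. Thus Colliot-Thélène's conjecture holds for all surfaces.*

**Theorem C.**

1. *Let $\mathcal X$ be smooth and projective over $\mathcal O_K$, with special fibre $X_0$. Suppose its generic fibre $X$ is a K3 or abelian surface. Then the boundary map $CH^2(X,1)\to\operatorname{Pic}(X_0)$ has finite cokernel.*
2. *For every complex projective K3 or abelian surface $X$, the regulator $CH^2(X,1)\otimes\mathbb R\to H^3_{\mathcal D}(X,\mathbb R(2))$ is surjective.*

Part 1 is the non-archimedean Hodge-$\mathcal D$-conjecture for good reduction. Part 2 is a short deduction from [CL] and Buskin's theorem. It shows that every projective K3 surface of Picard number less than 20 has indecomposable $K_1$.

We do not prove that the second summand in Theorem B is finite in dimension $\ge3$, and we claim nothing over number fields.

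### Method

In §3 we show that, up to finite exponent, all zero-cycles come from an arbitrarily small open subset of $X(L)$, for one finite extension $L/K$. This leads to Theorem B in §4.

For a K3 surface, §5 produces an open set in which constant cycle curves are dense, together with an open set of their tangent directions. In §6 the implicit function theorem moves a torsion cycle onto such curves without changing its class. Theorems A and C follow in §7.

## 2. Preliminaries

The letter $L$ always denotes a finite extension of $K$, and $\operatorname{Nm}:CH_0(X_L)\to CH_0(X)$ is the push-forward. Thus $\operatorname{Nm}(z_L)=[L:K]z$. For $W\subset X(L)$, let $\langle W\rangle\subset CH_0(X_L)$ be the subgroup generated by $W$, and let $\langle W\rangle^0$ be its degree zero part. When we use complex geometry, we fix an abstract isomorphism $\bar K\cong\mathbb C$.

For an abelian variety $J$ over $L$, the group $J(L)$ is the product of a finite group and some $\mathbb Z_p^r$. The logarithm $J(L)\to\operatorname{Lie}J$ is a local isomorphism whose kernel is the torsion. It is analytic in families.

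For a surface $X$ over $K$ and $n\geq1$, the group $CH_0(X)[n]$ is finite [CTSS].

The following two lemmas are standard.

**Lemma 2.1.** *Let $x\in X(K)$ and $n\ge1$. Then $[y]-[x]\in nA_0(X)$ for all $y\in X(K)$ near $x$. One neighbourhood works for all $n$ prime to $p$.*

*Proof.* Choose a general finite morphism $X\to\mathbb P^d$, where $d=\dim X$, and general affine coordinates $s_1,\dots,s_d$ centred at the image of $x$. These are local coordinates at $x$. By Bertini's theorem, the preimages of the axes and of nearby parallel lines are smooth, geometrically connected curves. We call them *coordinate curves*.

A point near $x$ is joined to $x$ by $d$ short steps along coordinate curves. Each step gives a point close to the zero section in a family of Jacobians. Sufficiently close points are divisible by $n$, and by all integers prime to $p$. ∎

**Lemma 2.2** (Bloch–Srinivas [BS]).

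1. *Let $o\in X(K)$, and let $Z\subset X$ be a curve all of whose $\bar K$-points have class $[o]$ in $CH_0(X_{\bar K})_{\mathbb Q}$. Then some $M\ge1$ kills $[x]-[o]\in CH_0(X)$ for all $x\in Z(K)$.*
2. *If a self-correspondence $\Gamma$ of $X$ kills $T(X_{\bar K})$, then a nonzero multiple of $\Gamma$ kills $T(X)$.*

*Proof.* Suppose a correspondence from a variety $S$ to $X$ kills $CH_0(S_{\bar K})_{\mathbb Q}$. Since $\bar K$ has infinite transcendence degree, the correspondence sends the generic point of $S$ to a torsion class. A multiple of it is then supported over a divisor of $S$, and so kills $CH_0(S)$.

For (1), apply this to the normalizations of the geometrically irreducible components of $Z$. Only finitely many $K$-points remain, and each gives a torsion class.

For (2) we may enlarge $K$. Choose a smooth linear curve section $i:C\to X$, a point $o\in C(K)$, and a homomorphism $s:\operatorname{Alb}X\to J(C)$ with $i_*s=n\geq1$. The map
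$$x\mapsto n([x]-[o])-i_*s\operatorname{alb}([x]-[o])$$
is induced by a correspondence. It takes values in the Albanese kernel and acts there as multiplication by $n$. Apply the first paragraph to its composite with $\Gamma$. ∎

## 3. Zero-cycles are generated in bounded degree

The degree-lowering step below is modelled on Deligne's argument for $\ell$-adic sheaves over finite fields [EK].

**Proposition 3.1.** *Let $\mathcal Y$ be projective and strictly semistable over $\mathcal O_K$, with generic fibre a variety $Y$ of dimension $d\geq1$. Assume that the components of the special fibre are geometrically irreducible. Then $(d-1)!\,CH_0(Y)$ lies in the subgroup generated by unramified closed points of some bounded degree.*

*Proof.* Let $K_m/K$ be the unramified extension of degree $m$. Let $\mathcal O_m$ be its ring of integers and $k_m$ its residue field, of order $q^m$. Let $G_n\subset CH_0(Y)$ be generated by the generic fibres of those closed subschemes of $\mathcal Y$ that are finite étale over $\mathcal O_K$ of degree at most $n$.

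Call a $k_m$-point of $\mathcal Y$ *primitive* if it is defined over no smaller $k_{m'}$. Call an $\mathcal O_m$-point primitive if its reduction is primitive. Such a point is a closed immersion into $\mathcal Y$, so its norm lies in $G_m$.

**Claim.** *There is a constant $c$ with the following property. If a closed subscheme $Z\subset\mathcal Y_{\mathcal O_m}$ is finite étale of degree $n\geq1$ over $\mathcal O_m$, and $q^m\ge(n+1)^c$, then the norm of its generic fibre lies in $G_m$.*

Fix a projective embedding of $\mathcal Y$. Write $\operatorname{poly}(n)$ for quantities bounded by polynomials in $n$ that depend only on this embedding. Put $Q=q^m$.

*Step 1: a curve through $Z$.* By regularity, $Z$ lies in the smooth locus. Work first on the geometric special fibre. Forms of degree $n+1$ vanishing on $Z$ have arbitrary 1-jets at points outside $Z$, and arbitrary differentials at points of $Z$. So a general such form is transversal to all strata.

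Among all forms of degree $n+1\geq2$, the non-transversal ones make up a hypersurface. It is the union of the dual varieties of the Veronese images of the strata. Its degree is bounded by the top Chern numbers of the bundles of 1-jets, hence by $\operatorname{poly}(n)$. If $Q$ exceeds this degree, there is a transversal form over $k_m$ vanishing on $Z$. Lift it to a form over $\mathcal O_m$ vanishing on $Z$.

After $d-1$ such cuts we obtain a flat curve $\mathcal C\supset Z$ over $\mathcal O_m$, smooth along $Z$, with nodal special fibre $\Gamma$. The components $\Gamma_i$ are smooth and geometrically connected. Their degrees and genera, and the number of nodes, are $\operatorname{poly}(n)$.

*Step 2: primitive sections generate $\operatorname{Pic}\mathcal C$.* Let $A_i$ be the set of primitive $k_m$-points of $\Gamma_i$ other than the nodes. A projective curve of degree $\delta$ has $O(\delta q^{m'})$ points with coordinates in $k_{m'}$. So $A_i$ omits at most $\operatorname{poly}(n)\sqrt Q$ points of $\Gamma_i(k_m)$. By Weil's bound,
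$$|A_i|\ge Q-\operatorname{poly}(n)\sqrt Q.$$

Suppose $A_i$ does not generate the ray class group of $\Gamma_i$ with modulus the nodes. Then some character of this group is trivial on $A_i$ and nontrivial in degree zero. Its sum over the $k_m$-points has absolute value at least $Q-\operatorname{poly}(n)\sqrt Q$. Weil's bound for this sum is $\operatorname{poly}(n)\sqrt Q$, which is a contradiction for large $c$. Hence $A=\bigcup A_i$ generates $\operatorname{Pic}\Gamma$.

For large $c$ we also have $|A_i|>\deg\omega_\Gamma|_{\Gamma_i}$, so $H^1(\Gamma,\mathcal O(A))=0$. Lift $A$ to a sum $\tilde A$ of sections. If $\mathcal L\in\operatorname{Pic}\mathcal C$ is trivial on $\Gamma$, then the canonical section of $\mathcal O(A)$ lifts to $\mathcal L(\tilde A)$. The divisor of the lifted section is another lift of $A$.

So primitive sections generate $\operatorname{Pic}\mathcal C$. Applying this to $\mathcal O(Z)$ proves the Claim.

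*Step 3: lowering degrees.* Let $Z\subset\mathcal Y$ be finite étale of large degree $n$. Apply the Claim to $Z_{\mathcal O_m}$ for $m=n-1$ and $m=n-2$. Both $(n-1)[Z_K]$ and $(n-2)[Z_K]$ lie in $G_{n-1}$, so $[Z_K]$ does too. Thus the groups $G_n$ stabilize at a group $G$.

*Step 4: arbitrary points.* Let $\mathcal V$ be a sufficiently positive twist of a vector bundle of rank $r$ on $\mathcal Y$. We show that $c_d(\mathcal V|_Y)\in G$. We may assume $r\ge d$.

On the special fibre, sections of $\mathcal V$ generate its 1-jets. So $r-d+1$ general sections become dependent along a reduced finite subscheme of the smooth locus. Such sections exist over $k_m$ for all large $m$, and they lift to $\mathcal O_m$. The degeneracy scheme of the lifts is finite étale, has degree independent of $m$, and represents $c_d$. By the Claim, $m\,c_d(\mathcal V|_Y)\in G$ for all large $m$. Hence $c_d(\mathcal V|_Y)\in G$.

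Now let $x\in Y$ be a closed point. Since $\mathcal Y$ is regular, $[\mathcal O_x]=[\mathcal V|_Y]-[\mathcal W|_Y]$ in $K_0(Y)$ for some bundles $\mathcal V,\mathcal W$ on $\mathcal Y$. This remains true after twisting both. Therefore
$$\pm(d-1)!\,[x]=c_d(\mathcal V|_Y)-c_d(\mathcal W|_Y)\in G.\qquad ∎$$

**Proposition 3.2.** *For every variety $X$ over $K$ there is a finite extension $L_0/K$ with the following property. Let $L\supset L_0$ be finite and Galois over $K$, and let $W\subset X(L)$ be open and nonempty. Then there is $M\ge1$ such that $Mz_L\in\langle W\rangle$ for all $z\in CH_0(X)$.*

*Proof.* By de Jong [dJ, 6.5], there is a generically finite surjection $Y\to X$ with $Y$ as in Proposition 3.1 over a finite extension of $K$. The cokernel of $CH_0(Y)\to CH_0(X)$ is killed by the degree.

Choose $L_0$ to contain the residue fields of the generators in Proposition 3.1. Then $CH_0(X)/\operatorname{Nm}\langle X(L)\rangle$ has finite exponent. Since $L/K$ is Galois, a fixed multiple of every $z_L$ lies in $\langle X(L)\rangle$. It remains to show that $\langle X(L)\rangle/\langle W\rangle$ has finite exponent.

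Fix $w\in W$ and $x\in X(L)\setminus\{w\}$. For $y$ near $x$, choose a smooth algebraic family of curves $C_y$ through $w$ and $y$, of genus $g$. The set $C_x(L)\cap W$ is infinite, so it contains $g$ points imposing independent conditions on 1-forms. The Abel–Jacobi map is étale at this $g$-tuple. Hence the degree zero divisors supported in $W$ cover a neighbourhood of $0\in J(C_x)(L)$ in the total space of the family of Jacobians.

As $J(C_x)(L)$ is compact, some multiple $M([x]-[w])$ lies in this neighbourhood. So does $M([y]-[w])$ for $y$ near $x$. We conclude by compactness of $X(L)$. ∎

## 4. Proof of Theorem B

**Lemma 4.1.** *Let $\chi:A_0(X)\to\mathbb Z_p$ be a homomorphism and let $x_0\in X(K)$. There is $\omega\in H^0(X,\Omega^1)$ such that, for $x$ near $x_0$,*
$$\chi([x]-[x_0])=\operatorname{Tr}_{K/\mathbb Q_p}\int_{x_0}^x\omega .$$

*Proof.* Put $h(x)=\chi([x]-[x_0])$. Let $C\subset X$ be a smooth connected curve with a $K$-point. Every homomorphism $J(C)(K)\to\mathbb Z_p$ is continuous. So there is a unique regular 1-form $\omega_C$ with
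$$h|_{C(K)}=\operatorname{Tr}\int\omega_C+\text{const}. \tag{2}$$
In particular we may assume $d=\dim X\ge2$.

*Step 1: $h$ is $\mathbb Q_p$-analytic near $x_0$.* Use the coordinates of Lemma 2.1. We show by induction on $j$ that $h$ is locally analytic in $(s_1,\dots,s_j)$ when the other coordinates are fixed.

By (2), on the coordinate curves in direction $s_j$ we have
$$h=\sum_i c_i(s_1,\dots,s_{j-1})\,I_i(s_1,\dots,s_j).$$
The $I_i$ are the constant 1 and finitely many traces of abelian integrals. They are analytic, and linearly independent over $\mathbb Q_p$ as functions of $s_j$. Locally we can therefore solve for the $c_i$ from the values of $h$ on finitely many slices $s_j=\text{const}$. By induction the $c_i$ are analytic.

*Step 2: $h=\operatorname{Tr}H$ with $H$ analytic over $K$.* Expand $h$ as a power series in the conjugates $\tau(s_i)$, where $\tau$ runs over the $\mathbb Q_p$-embeddings $K\to\bar K$. For $\tau\ne\tau'$, let $B_{\tau\tau'}$ be the corresponding mixed block of the Hessian at a point near $x_0$.

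Every tangent vector $\xi$ is tangent to a smooth curve, so (2) gives $B_{\tau\tau'}(\tau\xi,\tau'\xi)=0$. The pairs $(\tau\xi,\tau'\xi)$ are Zariski dense, so $B_{\tau\tau'}=0$. Thus $h$ is a sum of series each involving only one $\tau$. Galois invariance gives $h=\operatorname{Tr}H$.

The closed form $\theta=dH$ satisfies $\theta|_C=\omega_C$ near $x_0$.

*Step 3: $\theta$ is a global form.* Let $C_t$ be the family of smooth linear curve sections of $X$, with $x_0\in C_0$. The forms $\omega_t=\theta|_{C_t}$ give an analytic section of the Hodge bundle near $t=0$. We claim that it is flat for the Gauss–Manin connection.

A tangent vector to the base gives a normal field on $C_0$. Lift it to a rational section $\xi$ of $T_X|_{C_0}$, regular at $x_0$. The covariant derivative of $\omega_t$ is represented by the Lie derivative along $\xi$, which is a rational 1-form on $C_0$. By Cartan's formula this form equals $d(\theta(\xi))$ near $x_0$.

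Take the normal field obtained by adding a linear form $l_1$, with $l_1(x_0)\ne0$, to one equation of $C_0$. Using another linear form $l_2$ instead multiplies the field by $f=l_2/l_1$, which we may take nonconstant on $C_0$. Put $F=\theta(\xi)$. Then both $dF$ and $d(fF)$ are rational. So $F\,df$ is rational, and hence $F$ is rational. The covariant derivative is therefore zero. These directions span the tangent space to the base, and the same argument applies at nearby $t$. This proves flatness.

Over $\mathbb C$, the Taylor series of $\omega_t$ is thus that of a flat holomorphic section of $H^1(C_t,\mathbb C)$ lying in $F^1$. All its analytic continuations lie in $F^1$. If $\omega_0$ paired nontrivially with a vanishing cycle, the Picard–Lefschetz formula would put a nonzero real class in $F^1$, which is impossible.

By Lefschetz theory, $\omega_0$ is therefore the restriction of a unique 1-form $\omega$ on $X$. By uniqueness, $\omega$ is defined over $K$. By flatness, $\omega_t=\omega|_{C_t}$ for $t$ near 0. The tangent lines of these curves fill an open set of tangent lines to $X$ near $x_0$, so $\theta=\omega$. ∎

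*Proof of Theorem B.* Put $A=A_0(X)$ and $T=T(X)$. Choose $L$ as in Proposition 3.2, with $X(L)\ne\emptyset$.

First, every homomorphism $\chi:A\to\mathbb Z_p$ kills $T$. Indeed, apply Lemma 4.1 over $L$ to $\chi\circ\operatorname{Nm}$. For a small open set $W$, this homomorphism factors through the Albanese map on $\langle W\rangle^0$. For $z\in T$, some nonzero multiple $Mz_L$ lies in $\langle W\rangle^0$. So $M[L:K]\chi(z)=0$.

Next let $G=\operatorname{Nm}\langle X(L)\rangle^0$, and choose $M\geq1$ with $MA\subset G$. By Lemma 2.1 and compactness, there is a finitely generated subgroup $G_0\subset G$ with
$$G\subset G_0+pMA\subset G_0+pG.$$
Let $P$ be the $\mathbb Z_p$-span of the image of $A$ in $\varprojlim A/p^n$. Iterating the inclusion shows that $MP$ lies in the $\mathbb Z_p$-span of $G_0$. So $P_{\rm tors}$ has finite exponent, and $P/P_{\rm tors}$ is free of finite rank. By the previous paragraph, $T$ maps into $P_{\rm tors}$. Hence there is $m\geq1$ with $mT\subset p^nA$ for all $n$.

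By Lemma 2.1 and Proposition 3.2, after replacing $m$ by a multiple we also have $mA\subset nA$ for all $n$ prime to $p$. So $mT\subset nA$ for all $n$.

The torsion of $A/T\subset\operatorname{Alb}_X(K)$ has finite order $r$. If $z\in T$ and $mz=nra$, then $ra\in T$. Therefore $mT\subset nT$ for all $n$. Thus $mT$ is divisible, and it has a complement in $T$ killed by $m$. For a surface this complement is finite by [CTSS]. ∎

## 5. Constant cycle curves are dense in an open set

Let $X$ be a K3 surface. After enlarging $K$, fix $o\in X(K)$ on a rational curve. Call a point of $X(\bar K)$ *special* if it has class $[o]$ in $CH_0(X_{\bar K})_{\mathbb Q}$. All points on rational curves are special [BV].

A *constant cycle curve* is a curve consisting of special points. The use of torsion multisections to produce such curves is due to Huybrechts and Voisin [Hu].

**Definition.** A *flexible arc of order $M$* through $x\in X(L)$ is a germ $b\mapsto\alpha(n^0,b)$ with the following properties:

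- $n^0\in\mathbb Z_p^r$, and $\alpha$ is an $L$-analytic map from a neighbourhood of $(n^0,0)$ in $L^r\times L$ to $X(L)$;
- $\alpha(n^0,0)=x$ and $\partial_b\alpha(n^0,0)\ne0$;
- $M([\alpha(n,b)]-[o])=0$ in $CH_0(X_L)$ whenever $n\in\mathbb Z^r$.

**Proposition 5.1.** *For every $L$ containing a suitable finite extension $L_1/K$, there are $M\ge1$ and a nonempty open set $W\subset X(L)$ with the following property. Through each point of $W$ pass flexible arcs of order $M$ in infinitely many tangent directions.*

### Two elliptic families

Chen and Gounelas [CG, Theorem A] prove that $X_{\bar K}$ contains integral curves of geometric genus one and arbitrarily large self-intersection whose normalizations move in non-isotrivial families. Choose two such families with different self-intersections:
$$\mathcal E\to B,\quad\varphi:\mathcal E\to X,\qquad\qquad\mathcal E'\to B',\quad\varphi':\mathcal E'\to X.$$
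Some ample divisor on $X_{\bar K}$ has only rational components (Bogomolov–Mumford). So after base change, both families have zero sections mapping to special points. In each fibre, the points with special image then form a subgroup closed under division.

After a further base change and shrinking, both families are pulled back from the Legendre family by étale maps $t:B\to\mathbb A^1$ and $y:B'\to\mathbb A^1$. We enlarge the ground field as needed to define these data.

The general members of the two families are distinct. So there is a dense open set $X^\circ\subset X$ over which $\varphi$ and $\varphi'$ are finite étale and the two families are transversal.

Let $k$ be $\mathbb C$ or a sufficiently large finite extension of $K$. Take $x\in X^\circ(k)$ with chosen $k$-rational lifts to $\mathcal E$ and $\mathcal E'$. Then $(t,y)$ are analytic coordinates near $x$. Let $u(t,y)$ and $v(t,y)$ be the elliptic logarithms on $\mathcal E$ and $\mathcal E'$, taken with respect to the standard Legendre differential. For $k=\mathbb C$ we choose local branches. We have $u_y\ne0$ and $v_t\ne0$.

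Below, analytic functions on a disc are convergent power series.

**Lemma 5.2.** *The functions $u(\cdot,y)$, as $y$ varies, span an infinite-dimensional space.*

*Proof.* Otherwise $u$ is a finite sum $\sum a_j(t)c_j(y)$. Then the differentials $u_y(t,y)\,dy$, as $t$ varies, span a finite-dimensional space. Each of them is an algebraic differential in $y$, being a pull-back of the invariant differential of $\mathcal E_t$. So they are all rational differentials on one curve $\Gamma$.

For each $t$, a common finite cover of $\Gamma$ and $\mathcal E_t$ therefore identifies a differential on $\Gamma$, necessarily regular, with the invariant differential of $\mathcal E_t$. Hence $\mathcal E_t$ is an isogeny factor of $J(\Gamma)$. Only countably many $j$-invariants occur among such factors. This contradicts non-isotriviality. ∎

**Lemma 5.3.** *Let $\ell_1(y),\ell_2(y)$ be analytic, with nonzero Wronskian at $y(x)$. For $a\in k^2$, let $Z_a$ be the local curve*
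$$v=a_1\ell_1(y)+a_2\ell_2(y).$$
*Suppose $x\in Z_{a^0}$ for some $a^0\in\mathbb Q^2$. Then arbitrarily near $x$ there are arcs $y=y_a(t)$ in the curves $Z_a$, with $a\in\mathbb Q^2$, that are analytic on a common disc $D$ and for which the functions $u(t,y_a(t))$ span an infinite-dimensional space.*

*Proof.* By the Wronskian condition, $(y,a)$ are local coordinates on the space of tangent lines on which $dy\ne0$. A nonzero analytic function of $(y,a)$ cannot vanish for all rational $a$ near $a^0$. So after moving $x$ and $a^0$ slightly, we may assume that $Z_{a^0}$ is transversal to $t=\text{const}$ at $x$. The implicit function theorem gives $y_a(t)$, analytic in $(a,t)$.

In the coordinates $(y,v)$, the curves $Z_a$ solve a linear equation $v''=P(y)v'+R(y)v$. In the coordinates $(t,y)$ this equation becomes
$$v_t\,\ddot y=\dot y\,\big(v_{tt}+2v_{ty}\dot y+v_{yy}\dot y^2-P\dot y(v_t+v_y\dot y)-Rv\dot y^2\big). \tag{3}$$
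The right side is polynomial in $\dot y$, and constant functions $y$ are also solutions.

Suppose the functions $u(t,y_a(t))$, for rational $a$ near $a^0$, span a finite-dimensional space. Then a nonzero linear differential operator $\Theta$ in $t$ kills them. By analyticity it kills them for all $a$ near $a^0$.

Using (3) to eliminate higher derivatives, write
$$\Theta\big(u(t,y(t))\big)=F(t,y,\dot y)$$
for solutions of (3). Here $F$ is polynomial in $\dot y$ with analytic coefficients. It vanishes on the open set filled by the 1-jets of the $y_a$, so $F=0$. Taking constant solutions gives $\Theta u(\cdot,y)=0$ for all $y$. This contradicts Lemma 5.2. ∎

We pass between complex and $p$-adic logarithms using the inhomogeneous Picard–Fuchs equation of R. Fuchs and Manin [Ma], recalled in [dAMS, §1]. Let $\mathcal D$ be the Legendre operator and $\sigma$ an algebraic section. Then
$$\mathcal D(\log\sigma)=\mu(\sigma), \tag{4}$$
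where $\mu(\sigma)$ is a rational function on the base. It is additive in $\sigma$ and given by a universal formula over $\mathbb Q$. Near the zero section, (4) is an identity of formal power series. By additivity it therefore holds for the $p$-adic logarithm as well.

### Proof of Proposition 5.1

*Step 1: two independent special sections.* Take $k=\mathbb C$, and apply Lemma 5.3 with the two families interchanged. Let $\ell_1,\ell_2$ be the periods of $\mathcal E$, and let $x\in X^\circ$ be the image of a torsion point.

For rational $a$, the curve $Z_a$ lies in the image of a torsion multisection. So it is algebraic and consists of special points. We obtain algebraic germs of sections of $\mathcal E'$ that have special images and whose logarithms span an infinite-dimensional space.

The kernel of $\mathcal D$ has dimension two. So two of these sections, $\sigma_1$ and $\sigma_2$, have linearly independent $\mu(\sigma_1)$ and $\mu(\sigma_2)$. Make a base change so that they are sections over $B'$, and shrink $X^\circ$ accordingly.

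*Step 2: infinitely many sections over one $p$-adic disc.* Now let $\ell_i$ be the $p$-adic logarithm of $\sigma_i$. By (4), $\ell_1$ and $\ell_2$ are linearly independent on every disc.

Choose a torsion point of $\mathcal E'$ over $X^\circ$ at which their Wronskian is nonzero, and let $x$ be its image. Let $L_1$ be a field of definition for all the data, including a lift of $x$ to $\mathcal E$. Apply Lemma 5.3 with $k=L_1$ and $a^0=0$.

Let $m$ be a common denominator of $a\in\mathbb Q^2$. For $e'$ in the lift of $Z_a$ to $\mathcal E'$, the point $me'-ma_1\sigma_1-ma_2\sigma_2$ has logarithm zero. It is therefore torsion, of locally constant order. By the identity theorem, the whole arc $y=y_a(t)$ lies on an algebraic constant cycle curve.

Lift these arcs to $\mathcal E$. We obtain analytic sections $s_1,s_2,\dots$ over a disc $D$, defined over $L_1$. Each $\varphi s_i$ lies on a constant cycle curve, and the functions $f_i=\log s_i$ are linearly independent.

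*Step 3: their 1-jets span over $\mathbb Q_p$.* Let $L\supset L_1$, and centre $D$ at 0. We claim that for some $b_1\in D(L)$, the vectors $(f_i(b_1),f_i'(b_1))$ span $L^2$ over $\mathbb Q_p$.

Let $\tau_1,\dots,\tau_e$ be the $\mathbb Q_p$-embeddings $L\to\bar K$. On finitely supported sequences $(c_i)$ in $\bar K$, consider the $2e$ functionals
$$\sum_i c_if_i^{\tau_j}(\beta_j),\qquad\sum_i c_i(f_i^{\tau_j})'(\beta_j)\qquad(1\le j\le e).$$
We can choose the points $\beta_j$ successively so that these functionals are independent. Indeed, the common kernel of the earlier functionals has finite codimension. So it contains two sequences giving independent series $\sum c_if_i^{\tau_j}$. Choose $\beta_j$ away from the zeros of their Wronskian.

Thus some $2e\times2e$ minor is a nonzero power series in $(\beta_1,\dots,\beta_e)$. The points $(\tau_1b,\dots,\tau_eb)$, for $b\in D(L)$, form a $\mathbb Z_p$-lattice spanning $\bar K^e$. So the minor is nonzero at one of them. This proves the claim.

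*Step 4: the arcs.* Choose $s_1,\dots,s_r$ whose jets span at $b_1$. Replace them by multiples, so that near $b_1$ they lie close to the zero section and $s_i=\exp f_i$. Put
$$\alpha(n,b)=\varphi\Big(\exp\sum_{i=1}^r n_if_i(b)\Big).$$

Apply Lemma 2.2(1) over $L$ to the curves containing the images of $s_1,\dots,s_r$ and of the zero section. By the group law on the fibres, one integer $M\geq1$ kills $[\alpha(n,b)]-[o]$ for all $n\in\mathbb Z^r$ and all $b\in L$ near $b_1$.

For $n\in\mathbb Z_p^r$ and $b$ near $b_1$, the map
$$(n,b)\mapsto\Big(b,\ \sum n_if_i(b),\ \sum n_if_i'(b)\Big)\in L^3$$
is a submersion of $\mathbb Q_p$-manifolds. So the tangent lines of these sections fill an open set of tangent lines to $\mathcal E$. Restrict to the locus where $\varphi$ is étale. We obtain a nonempty open set of tangent lines to $X$, each tangent to a flexible arc of order $M$. Let $W$ be its image in $X(L)$. ∎

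## 6. Moving torsion cycles

We first represent rational equivalences by curves whose deformations are unobstructed. An *immersed curve* is an unramified morphism $\nu:C\to X_L$ from a smooth projective geometrically connected curve.

**Lemma 6.1.** *Let $X$ be a surface and $w\in X(L)$. Every rationally trivial zero-cycle on $X_L$ is a sum of cycles $\nu_*\delta$, where $\delta$ is a principal divisor on an immersed curve $C$ with $w\in\nu(C(L))$.*

*Proof.* Let $C$ be the normalization of an integral curve in $X_L$. A suitable rational function embeds $C$ in $X\times\mathbb P^1$. Choose an $L$-point $w'\notin C$ over $w$. By the Bertini theorem of Altman–Kleiman, there is a smooth ample surface $S\subset X\times\mathbb P^1$ containing $C$ and $w'$.

Call a curve in $S$ *good* if it is smooth and ample, contains $w'$, and is unramified over $X$. The tangent lines of $S$ that are killed by the projection to $X$ form a family of dimension at most one. So a general member through $w'$ of a sufficiently ample system is good. In particular $C\sim C_1-C_2$ on $S$, with $C_1$ and $C_2$ good.

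Let $H$ be ample on $S$ and let $m$ be large. We claim that every reduced divisor of class $mH|_C$ is cut out by a good curve in $|mH|$. Its equation lifts to $S$, and we may add any multiple of the equation of $C$. Subject to vanishing at $w'$, this leaves the following data arbitrary:

- the 1-jet at any point outside $C\cup\{w'\}$;
- the tangent direction at $w'$;
- the tangent direction, transversal to $C$, at each point of the divisor.

The same dimension count proves the claim.

If $A$ and $B$ are two general such curves, then
$$(A-B)\cdot C=A\cdot(C-C_1+C_2)-B\cdot(C-C_1+C_2)+(A-B)\cdot C_1-(A-B)\cdot C_2.$$
The right side is a sum of principal divisors on good curves.

It remains to see that the differences $(A-B)\cdot C$, for all large $m$, generate the principal divisors on $C$. For any closed point $P$, there is such a difference $P+R-R'$ with $R+R'$ reduced and disjoint from any given finite set. Modulo these differences, a principal divisor becomes $R_1-R_2$ with $R_1$ and $R_2$ reduced and effective. Adding a general divisor of class $mH|_C-R_1$ to both terms gives a difference of the required form. ∎

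**Proposition 6.2.** *Let $X$ be a K3 surface, and let $L,W,M$ be as in Proposition 5.1. Then $M$ kills the torsion of $\langle W\rangle$.*

*Proof.* Let $z=\sum a_i[w_i]$, with $w_i\in W$, be a nonzero cycle such that $Nz$ is rationally trivial for some $N\geq1$. We will deform $z$, without changing its class, to a cycle whose class is killed by $M$.

*Step 1: deforming the relation.* By Lemma 6.1,
$$Nz=\sum_{j\ge1}\nu_{j*}\delta_j,$$
where $\delta_j$ is a principal divisor on an immersed curve $\nu_j:C_j\to X_L$ that has an $L$-point over $W$. Choose a smooth ample curve $\nu_0:C_0\hookrightarrow X_L$ through all the $w_i$ and all the points $\nu_j(P)$ with $P\in\operatorname{supp}\delta_j$. We take it transversal to $\nu_j$ at each such $P$.

Let $g_j$ be the genus of $C_j$. Since $X$ is a K3 surface, the normal bundle $\mathcal N_j$ of $\nu_j$ is isomorphic to $\omega_{C_j}$. So the space of maps, with varying source, has a tangent space $H^0(\mathcal N_j)$ of dimension $g_j$.

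This space of maps also has dimension at least $g_j$; see [CGL, Theorem 2.11]. To recall the reason, deform $X_{\mathbb C}$ over a disc so that the curve class does not stay algebraic. The relative space of maps has dimension at least $\chi(\mathcal N_j)+1=g_j$, and it lies over the origin.

Hence $\nu_j$ extends to a family $\mathcal C_j$ over a smooth $L$-scheme $V_j$ with base point $0\in V_j(L)$ and $T_0V_j=H^0(\mathcal N_j)$. Put $V=\prod_{j\ge0}V_j$, and pull all the families back to $V$.

By transversality, $\mathcal C_j\times_{X\times V}\mathcal C_0$ is étale over $V$ at the point determined by $P\in\operatorname{supp}\delta_j$. After replacing $V$ by an étale neighbourhood of $0$ with the same residue field, this point extends to a finite étale family. Its two projections give relative divisors on $\mathcal C_j$ and $\mathcal C_0$.

Sum these divisors with the multiplicities in $\delta_j$, using the opposite sign on $\mathcal C_0$. We obtain relative divisors $\delta_j(t)$ for $j\geq0$ and $t\in V$, with
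$$\delta_j(0)=\delta_j\ \ (j\ge1),\qquad\delta_0(0)=-Nz,\qquad\sum_{j\ge0}\nu_{j,t*}\delta_j(t)=0. \tag{5}$$

*Step 2: markings.* Mark each point $w_i\in C_0$ with weight $a_i$.

Each $C_j$, for $j\ge0$, has infinitely many $L$-points over $W$. Choose $g_j$ of them imposing independent conditions on $H^0(\omega_{C_j})$. Mark each of these *auxiliary points* twice, with weights $\lambda$ and $-\lambda$. The nonzero integer $\lambda$ will be chosen below.

Index all markings by $k$. Each marking has a curve $C_{j(k)}$, a point $x_k$ and a weight $a_k$. For each $k$, choose a flexible arc $\alpha_k(n_k^0,\cdot)$ of order $M$ through the image of $x_k$, transversal to the branch at $x_k$. For the two markings of an auxiliary point, choose different tangent directions.

For $(t,n)$ near $(0,n^0)$, where $n=(n_k)$, the deformed branch meets the arc $\alpha_k(n_k,\cdot)$ in a point $x_k(t,n)\in C_{j(k),t}(L)$. This point depends analytically on $(t,n)$. We want to solve the equations
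$$\delta_j(t)+N\sum_{j(k)=j}a_k\,x_k\ \sim\ 0\quad\text{on }C_{j,t}\qquad(j\ge0) \tag{6}$$
with $x_k=x_k(t,n)$. By (5), they hold at $(0,n^0)$.

*Step 3: the implicit function theorem.* Take logarithms in the Jacobians, and trivialize their Lie algebras over $V$. Near $(0,n^0)$, the equations (6) become
$$\Phi_0(t,n)+N\lambda\,\Phi_1(t,n)=0\quad\text{in }\bigoplus_j H^1(C_j,\mathcal O).$$
Here $\Phi_1$ is the sum of the logarithms of the differences $x^+-x^-$ of the auxiliary pairs, and $\Phi_0$ collects the remaining terms.

We claim that $\partial\Phi_1/\partial t$ is invertible at $(0,n^0)$. It is block diagonal, and its $j$-th block is the composite
$$H^0(\mathcal N_j)\longrightarrow\bigoplus_x\mathcal N_{j,x}\longrightarrow\bigoplus_xT_xC_j\longrightarrow H^1(C_j,\mathcal O),$$
where $x$ runs over the $g_j$ auxiliary points.

The first map is evaluation, and the last is the derivative of the Abel–Jacobi map. Both are isomorphisms, by the choice of the points and because $\mathcal N_j\cong\omega_{C_j}$. The middle map at $x$ is the difference of the two splittings of
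$$0\to T_xC_j\to T_{\nu_j(x)}X\to\mathcal N_{j,x}\to0$$
given by the two arcs. It is nonzero because their tangent directions differ. This proves the claim.

For all but finitely many integers $\lambda$, the $t$-derivative of $\Phi_0+N\lambda\Phi_1$ is therefore invertible. Fix such a $\lambda\ne0$. Then (6) has a solution $t(n)\in V(L)$ for every $n$ near $n^0$, and $t(n)\to0$ as $n\to n^0$.

Take $n$ with integer entries. Then every marked point maps to a point $x'$ with $M([x']-[o])=0$. So the degree zero cycle
$$z'=\sum_k a_k\,[\nu_{j(k),t}(x_k)]$$
satisfies $Mz'=0$ in $CH_0(X_L)$.

*Step 4: the class has not changed.* Let $\Lambda$ be the $L$-scheme of all pairs $(t,(x_k))$ satisfying (6), with no condition involving the arcs. The Abel–Jacobi map defining (6) is submersive in the auxiliary points at the initial configuration. So $\Lambda$ is smooth there.

Replace $\Lambda$ by a smooth connected affine neighbourhood of that configuration. Choose a smooth projective compactification $\bar\Lambda$ to which the evaluation maps $e_k:\Lambda\to X_L$ extend. Consider
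$$\psi=\sum_k a_k\,e_{k*}:CH_0(\bar\Lambda)\to CH_0(X_L).$$
Summing (6) over $j$ and using (5) shows that $N\psi$ kills every closed point of $\Lambda$. These points generate $CH_0(\bar\Lambda)$, so $\psi$ factors through $CH_0(\bar\Lambda)/N$.

By Lemma 2.1, $\psi$ is locally constant on $\bar\Lambda(L)$. For $n$ close enough to $n^0$, we get $z=z'$ in $CH_0(X_L)$. Hence $Mz=0$. ∎

Step 3 uses $h^0(\mathcal N_j)=g_j$, so that there are as many parameters as equations. This fails for the surfaces of general type in [AS].

## 7. Proofs of Theorems A and C

*Proof of Theorem A.* By Theorem B, $T(X)$ is the sum of a finite group and a divisible group. A divisible group whose torsion has finite exponent is torsion-free. Also $\operatorname{Alb}_X(K)$ has finite torsion. So it suffices to show that $T(X)_{\rm tors}$ has finite exponent. For this we may replace $K$ by a finite extension and $X$ by a birational surface.

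Let $X$ be a K3 surface. Choose $L$ Galois over $K$ and containing the fields $L_0$ and $L_1$ of Propositions 3.2 and 5.1. Let $W$ and $M$ be as in Proposition 5.1. By Proposition 3.2, there is $M'\geq1$ with $M'z_L\in\langle W\rangle$ for all $z\in CH_0(X)$. If $z$ is torsion, Proposition 6.2 gives $MM'z_L=0$. So $[L:K]MM'$ kills $CH_0(X)_{\rm tors}$.

Let $X$ be an abelian surface, and let $\iota=-1$. Then $\iota$ acts trivially on $T(X_{\bar K})$ [Bl]. By Lemma 2.2(2), some nonzero multiple $M(1-\iota)$ kills $T(X)$. Let $\pi$ be the double cover from the blow-up of $X$ along $X[2]$ to the Kummer surface. For $z\in T(X)$ we have
$$2Mz=M(z+\iota z)=M\pi^*\pi_*z.$$
So this case follows from the K3 case.

Every other minimal surface of Kodaira dimension $\le0$ has $p_g=0$, and then $T(X_{\bar K})=0$ by [BKL]. Apply Lemma 2.2(2) to the diagonal. ∎

*Proof of Theorem C(1).* The cokernel $I$ of the boundary map is finitely generated, since $\operatorname{Pic}(X_0)$ is. Let $A\subset CH_1(\mathcal X)$ be the kernel of the degree on the generic fibre, so that $CH_1(\mathcal X)\cong A\oplus\mathbb Z$. Localization gives an exact sequence
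$$0\to I\to A\to A_0(X)\to0.$$

For a prime $\ell\ne p$, the main theorem of [SS] and proper base change give
$$CH_1(\mathcal X)/\ell\cong H^4(X_0,\mu_\ell^{\otimes2}).$$
By the Weil conjectures this group is $\mathbb Z/\ell$ for almost all $\ell$, and then $A/\ell=0$. By Theorem A, $A_0(X)[\ell]=0$ for almost all $\ell$. Hence $I/\ell=0$ for some $\ell$, and $I$ is finite. ∎

*Proof of Theorem C(2).* By [CL, Theorem 1.1], the regulator is surjective on a nonempty open subset, in the classical topology, of the moduli space of polarized K3 surfaces of each degree. The same holds for polarized abelian surfaces.

Let $(X,H)$ be a polarized K3 surface. The group $SO(H^\perp\otimes\mathbb Q)$ is dense in $SO(H^\perp\otimes\mathbb R)$, which acts transitively on the period domain. So a rational isometry carries the period of $X$ to the period of a surface $X'$ in the open set above.

The resulting Hodge isometry $H^2(X',\mathbb Q)\cong H^2(X,\mathbb Q)$ is induced by an algebraic correspondence, by Buskin's theorem [Bu]. Regulators commute with correspondences, so surjectivity passes from $X'$ to $X$.

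For abelian surfaces, the orbits of $Sp_4(\mathbb Q)$ are dense in the Siegel upper half-space. So $X$ is isogenous to a surface in the open set, and the same argument applies. ∎
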